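# Transparent defects and non-semisimple invariants of 4-dimensional 2-handlebodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unimodular finite ribbon category $\mathcal C$ defines an invariant $J_{\mathcal C}$ of 4-dimensional 2-handlebodies up to 2-deformation. For $\mathcal C$ neither semisimple nor modular, it has been asked whether $J_{\mathcal C}$ can separate diffeomorphic handlebodies, as would be needed to prove Gompf's conjecture. We show that it cannot, for any $\mathcal C$ and in any characteristic. Under a mild hypothesis, which holds for all simply connected handlebodies, it does not separate homeomorphic handlebodies either. The proof lets the transparent line defects act on the canonical coend. This splits $J_{\mathcal C}$ into a chiral factor, from which stabilisations can be cancelled, and a delta function, which sees only the simple homotopy type.

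## 1 Introduction

Two handle decompositions of a smooth 4-manifold are always related by handle moves. Even when neither has handles of index above two, the general theory introduces 3-handles along the way. Gompf conjectured that these cannot always be avoided, already for the 4-ball [Gom91]. This is the four-dimensional counterpart of the expected failure of the Andrews–Curtis conjecture.

To prove such a statement one needs an invariant which respects the moves of 1- and 2-handles but is not a diffeomorphism invariant. Non-semisimple quantum invariants have been proposed for this purpose. In this article we show that those built from finite ribbon categories are all diffeomorphism invariants.

### 1.1 Background and previous results

A *2-handlebody* is a 4-manifold built from one 0-handle and finitely many 1- and 2-handles. A *2-deformation* is a sequence of isotopies, handle slides, and creations or cancellations of pairs consisting of a 1-handle and a 2-handle.

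Quinn proposed to study the analogous moves on 2-complexes by means of symmetric tensor categories [Qui95]. Bobtcheva and Messia constructed 2-deformation invariants from unimodular ribbon Hopf algebras [BM03]. Beliakova and De Renzi extended these to unimodular finite ribbon categories, and raised the possibility that they detect diffeomorphisms which are not 2-deformations [BD24]. A skein-theoretic version, which allows ribbon graphs in the boundary, was given in [CGHP23], with the detection of exotic smooth structures as one motivation.

The general negative results known to us rest on stabilisation. If the invariant of $S^2\times D^2$ or of the punctured $S^2\times S^2$ is non-zero, then that summand can be cancelled, and diffeomorphism invariance follows. This covers semisimple categories of non-zero dimension and modular categories. Stabilisation also underlies Reutter's theorem that semisimple field theories do not detect exotic structures [Reu23]. Related negative results are known for certain reductions modulo $p$ [BQ05] and for finite quotients of groups [BLM05]. The open case is the one in which every stabilisation makes the invariant vanish.

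Our approach has parallels with the construction of logarithmic conformal field theories by Hofer and Runkel [HR25]. They separate a chiral part, governed by non-semisimple surgery calculus, from a system of topological defects. Line defects act on the canonical coend by multiplication, and this action is not semisimple [HR25, Sec. 6.3.4]. Non-degeneracy of the two-point function is proved by trading an index one surgery for a Kirby-coloured meridian [HR25, Sec. 6.2.2].

That trade needs modularity. We obtain non-degeneracy for an arbitrary category by dividing out the action of the *transparent* line defects. What is lost in the quotient is controlled by the nilpotent part of this action.

Several ingredients have earlier sources. The quotient of the coend by the radical of its pairing appears in [Lyu95], and its semisimple analogue is modularisation [Bru00, Müg00]. The description of simple homotopy equivalences of 2-complexes by commutators of relators is due to Quinn and to Hog-Angeloni and Metzler, see [HM93].

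### 1.2 Statement of the main results

We allow a $\mathcal C$-coloured ribbon graph $\Gamma\subset\partial W$, which may be empty. Let $\mathcal E\subset\mathcal C$ be the Müger centre.

**Theorem** (Theorem 4.4). *Let $\mathcal C$ be a unimodular finite ribbon category over an algebraically closed field.*

1. *If $(W,\Gamma)$ and $(W',\Gamma')$ are diffeomorphic, then $J_{\mathcal C}(W,\Gamma)=J_{\mathcal C}(W',\Gamma')$.*
2. *The same holds if they are only homeomorphic, provided that $H_1(W;\mathbb Z/2)=0$ or that $\mathcal E$ is unimodular.*

The category $\mathcal E$ is unimodular whenever its twist is trivial (Remark 4.5). We do not know whether the hypothesis in part 2 can be dropped altogether.

In particular, $J_{\mathcal C}$ equals $1$ on every contractible 2-handlebody with boundary $S^3$, and it does not detect cork twists. For symmetric categories we obtain:

**Corollary** (Corollary 5.2). *The invariant of finite 2-complexes defined by a unimodular finite symmetric tensor category depends only on the simple homotopy type.*

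No fibre functor is assumed, so this includes the exotic symmetric categories of positive characteristic. Our results concern the invariants only, and do not decide the conjectures of Gompf or of Andrews and Curtis.

Section 2 contains the algebra. In Section 3 we recall the invariant and put pairs of diffeomorphic handlebodies into a normal form. In Section 4 we factorise the invariant and prove the theorem. Section 5 gives consequences and an example.

### Conventions

The field $\Bbbk$ is algebraically closed, of any characteristic. Manifolds are compact, connected, oriented and smooth, and maps between them preserve orientations. Some morphisms are written in element notation. Such formulas abbreviate string diagrams, and they are unambiguous because only transparent objects are moved past others.

## 2 Algebraic preliminaries

### 2.1 Finite ribbon categories

Let $\mathcal C$ be a finite ribbon category with twist $\theta$. The coend
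$$L=\int^{X\in\mathcal C}X^*\otimes X,\qquad \iota_X\colon X^*\otimes X\to L,$$
is a Hopf algebra $(L,\mu,\eta,\Delta,\varepsilon,S)$ in $\mathcal C$ with a Hopf pairing $\omega$ [KL01].

In a diagram, an input $L$ is an arc of variable colour with both ends at the bottom. The product doubles an arc, the coproduct joins two arcs end to end, and $S$ reverses an arc. The pairing $\omega$ is the clasp of two 0-framed arcs. Every object carries the natural coaction
$$\rho_X=(\mathrm{id}_X\otimes\iota_X)\circ(\mathrm{coev}_X\otimes\mathrm{id}_X)\colon X\to X\otimes L .$$

For a Hopf algebra $A$ in $\mathcal C$ put $A^+=\ker\varepsilon$. The largest subobject of $A$ annihilated by left multiplication with $A^+$ is invertible, and is called the *object of integrals*. A non-zero integral and a non-zero cointegral pair non-trivially [KL01, Ch. 4].

The category $\mathcal C$ is unimodular if and only if the object of integrals of $L$ is $\mathbf 1$ [Shi17]. We assume this from now on. There are then a two-sided integral $\Lambda\colon\mathbf 1\to L$ and a two-sided cointegral $\lambda\colon L\to\mathbf 1$ with $S\Lambda=\Lambda$ and $\lambda\Lambda=1$. The natural endomorphism
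$$c_X=(\mathrm{id}_X\otimes\lambda)\circ\rho_X$$
has the *cutting property*: it factors through a direct sum of copies of $\mathbf 1$ [BD24, CGHP23].

### 2.2 Transparent defects acting on the coend

Let $\mathcal E$ be the Müger centre, that is, the subcategory of objects with trivial double braiding with all of $\mathcal C$. Its coend $O$ is a Hopf subalgebra of $L$ [Shi19]. It is transparent and central in $L$. On $\mathcal E$ the twist is monoidal and squares to the identity, so $\theta_O=\mathrm{id}$.

Multiplication by $O$ on $L$ places a transparent line defect parallel to an arc. We write
$$K\subset O\ \text{ for the object of integrals of }O,\qquad \bar L=L/O^+L .$$
Thus $K$ is invertible and transparent with $\theta_K=\mathrm{id}$, and $\bar L$ is a quotient Hopf algebra of $L$.

**Lemma 2.1.** *Multiplication induces a monomorphism $\nu\colon K\otimes\bar L\to L$, whose image is the largest subobject annihilated by $O^+$. There is a unique $\bar\Lambda\colon K^*\to\bar L$ with*
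$$\Lambda=\nu\circ(\mathrm{id}_K\otimes\bar\Lambda)\circ\mathrm{coev}_K, \tag{2.1}$$
*and it is a non-zero two-sided integral of $\bar L$.*

*Proof.* For an $O$-module $M$ in $\mathcal C$, let $M^O$ be the largest subobject annihilated by $O^+$. The action gives a natural morphism $\nu_M\colon K\otimes(M/O^+M)\to M^O$. It is invertible for free modules $O\otimes Y$, and hence for projective modules.

Restriction from $L$-modules to $O$-modules is a tensor functor between finite tensor categories. It is surjective, because $M$ is a quotient of $O\otimes M\subset L\otimes M$. Surjective tensor functors preserve projective objects [EGNO, Thm. 6.1.16]. Therefore $L\otimes P$ is a projective $O$-module for any projective $P\neq0$ in $\mathcal C$. So $\nu_L\otimes\mathrm{id}_P$ is invertible, and hence so is $\nu_L$.

The integral $\Lambda$ lands in $L^O$, which gives (2.1). Since $\nu$ is injective and $L$-linear on both sides, $\bar\Lambda$ is a two-sided integral. ∎

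**Lemma 2.2.** *The pairing $\omega$ descends to a non-degenerate pairing $\bar\omega$ on $\bar L$. The morphism*
$$h=\bar\omega\circ(\bar\Lambda\otimes\bar\Lambda)\colon K^*\otimes K^*\to\mathbf 1$$
*is an isomorphism.*

*Proof.* Transparent strands can be removed from a clasp, so $\omega$ descends.

We use three facts from [Shi19].

- The Drinfeld centre $\mathcal Z(\mathcal C)$ is equivalent to the category of $L$-modules in $\mathcal C$.
- On the image of $\mathcal C\boxtimes\mathcal C^{\mathrm{rev}}\to\mathcal Z(\mathcal C)$, the action of $L$ is obtained from a coaction by means of $\omega$.
- A tensor subcategory $\mathcal D\subset\mathcal Z(\mathcal C)$ and its centraliser $\mathcal D'$ satisfy $\operatorname{FPdim}\mathcal D\cdot\operatorname{FPdim}\mathcal D'=(\operatorname{FPdim}\mathcal C)^2$.

By the third fact, $\mathcal C$ and $\mathcal C^{\mathrm{rev}}$ are each other's centralisers. The centraliser of the subcategory $\mathcal C\vee\mathcal C^{\mathrm{rev}}$ which they generate is therefore $\mathcal C\cap\mathcal C^{\mathrm{rev}}=\mathcal E$. Comparing dimensions again gives $\mathcal C\vee\mathcal C^{\mathrm{rev}}=\mathcal E'$.

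An $L$-module lies in $\mathcal E'$ exactly when $O$ acts on it through $\varepsilon$. In particular the module $\bar L$ lies in $\mathcal C\vee\mathcal C^{\mathrm{rev}}$. By the second fact it is a subquotient of a module annihilated by the radical of $\omega$. So this radical is contained in $O^+L$, and $\bar\omega$ is non-degenerate.

It follows that $\bar\omega(\bar\Lambda\otimes-)$ is a non-zero cointegral of $\bar L$. Hence $h\neq0$, and $h$ is invertible because its source and target are simple. ∎

### 2.3 Delta functions

For a commutative algebra $R$ in $\mathcal E$, the algebra morphisms $O\to R$ form a group $\mathcal G(R)$ under convolution. The twist defines an element $z\in\mathcal G(\mathbf 1)$ by
$$z\circ\iota_E=\mathrm{ev}_E\circ(\mathrm{id}\otimes\theta_E).$$
It is central in every $\mathcal G(R)$ and satisfies $z^2=1$.

For $r=(r_1,\dots,r_m)\in\mathcal G(R)^m$ define the *delta function*
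$$\delta(r)\colon K^{\otimes m}\to R,\qquad k_1\otimes\dots\otimes k_m\mapsto r_1(k_1)\cdots r_m(k_m).$$
Let $I(r)\subset R$ be the ideal generated by the $r_j(O^+)$. It is the smallest ideal modulo which all $r_j$ become trivial, so it depends only on the normal closure of the $r_j$. It annihilates the image of $\delta(r)$.

**Lemma 2.3.** *Let $\epsilon=\pm1$ be the scalar by which the braiding acts on $K\otimes K$. Then $S\bar\Lambda=\epsilon\bar\Lambda$.*

*Proof.* The antipode acts on $K$ by a scalar $s$. Since $r_j(O^+)$ annihilates $r_j(K)$, the delta function does not change when one entry is multiplied, on either side, by another entry or its inverse.

Let $x,y\in\mathcal G(O\otimes O)$ be the two tautological points. The chain
$$(x,y)\to(xy,y)\to(xy,x^{-1})\to(y,x^{-1})$$
gives $\delta(x,y)=s\epsilon\,\delta(x,y)$, so $s=\epsilon$. The claim follows by applying $S$ to (2.1) and using $S\Lambda=\Lambda$. ∎

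The next statement replaces cancellation of stabilisations for the transparent part of the invariant.

**Proposition 2.4.** *Let $\Pi\subset\mathcal G(R)$ be a subgroup. Suppose that $r,r'\in\Pi^m$ have the same normal closure $N$ in $\Pi$, and that $r'_j\in r_j[N,N]$ for all $j$. Then $\delta(r)=\delta(r')$.*

*Proof.* **Step 1: the local factor of $O$.** By [CSZ25], an algebra in a finite tensor category without non-zero nilpotent ideals is a finite product of simple algebras. We apply this to the quotient of $O$ by its largest nilpotent ideal. The counit picks out one of the simple factors.

By the Chinese remainder theorem, $O=O_0\times O_1$, where $O_1\subset O^+$ and $O_0\cap O^+$ is nilpotent. Let $e\colon\mathbf 1\to O$ be the unit of $O_0$. Since $1-e$ lies in $O^+$, we have $K\subset O_0$.

**Step 2: localisation.** Put $I=I(r)=I(r')$ and $e_r=\prod_jr_j(e)$. The idempotent $1-e_r$ lies in $I$, and $e_rI$ is nilpotent. Hence $(1-e_r)R=I^t$ for large $t$, and so $e_r=e_{r'}$.

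Both delta functions take values in $e_rR$. Replacing $R$ by $e_rR$, we may assume that $I$ is nilpotent. All $r_j$ and $r_j'$ then factor through $O_0$.

**Step 3: a unipotent automorphism.** Let $\mathfrak n$ be the augmentation ideal of $O_0^{\otimes m}$, and put
$$T=R\otimes O_0^{\otimes m},\qquad \mathfrak a=R\otimes\mathfrak n .$$
Let $y_1,\dots,y_m\in\mathcal G(T)$ be the tautological points.

Write $r_j'=r_ju_j(r)$, where $u_j(r)$ is a product of commutators of products of $\Pi$-conjugates of the $r_i^{\pm1}$. Set $y_j'=y_ju_j(y)$, keeping the conjugating elements.

The $y_i$ and their conjugates are trivial modulo $\mathfrak a$. The kernel of $\mathcal G(T/\mathfrak a^2)\to\mathcal G(T/\mathfrak a)$ is abelian. Therefore $y_j'\equiv y_j$ modulo $\mathfrak a^2$.

As $\mathfrak a$ is nilpotent, each $y_j'$ factors through $O_0$. So there is an $R$-algebra endomorphism $\varphi$ of $T$ with $\varphi\circ y_j=y_j'$. It is the identity modulo $\mathfrak a^2$, and hence it is the identity on every $\mathfrak a^t/\mathfrak a^{t+1}$.

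The last non-zero power of $\mathfrak n$ is annihilated by $\mathfrak n$. It is therefore the object of integrals $K^{\otimes m}$ of $O^{\otimes m}$. Thus $\varphi$ is the identity on $R\otimes K^{\otimes m}$, which says that $\delta(y')=\delta(y)$. Now apply the $R$-algebra morphism $T\to R$ which sends each $y_j$ to $r_j$. ∎

## 3 Handlebodies and their invariants

### 3.1 Based links

We fix a ball $D$ in the boundary of the 0-handle and attach all handles away from it. A *decoration* of $W$ is a $\mathcal C$-coloured ribbon graph $\Gamma$ in $\partial W\setminus D$, which may end on $\partial D$.

Diffeomorphisms and homeomorphisms of decorated handlebodies are required to be smooth on the boundary, to be the identity on $D$, and to match the decorations. For empty decorations the first two conditions can always be arranged by an isotopy.

Let $X$ be the union of the 0-handle and $n$ 1-handles, drawn as dotted circles. Put
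$$F=\pi_1(X)=\langle x_1,\dots,x_n\rangle,\qquad \tilde F=F\times\langle z\mid z^2\rangle .$$
A *based link* $\ell=(\ell_1,\dots,\ell_m)$ is an ordered, oriented, framed link in $\partial X$, together with disjoint ribbons joining its components to $\partial D$. Attaching 2-handles along $\ell$ gives $W$.

The component $\ell_j$ represents a word $R_j\in F$ and has a framing coefficient $f_j$. Set
$$r_j=R_jz^{f_j}\in\tilde F .$$
Let $N(\ell)\subset F$ and $\tilde N(\ell)\subset\tilde F$ be the normal closures of the $R_j$ and of the $r_j$. Then $\pi=\pi_1(W)=F/N(\ell)$.

Let $\tilde W$ be the universal cover and $\tilde X$ the preimage of $X$. The cores of the 2-handles form a basis of the $\mathbb Z[\pi]$-module
$$C(\ell)=H_2(\tilde W,\tilde X).$$
The boundary map $C(\ell)\to H_1(\tilde X)=N/[N,N]$ sends the $j$-th basis vector to the class of $R_j$.

By a *move* we mean one of the following operations:

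- (M0) an isotopy in $\partial X\setminus D$;
- (M1) a change of one base ribbon;
- (M2) an exchange of two adjacent components, or a reversal of one component;
- (M3) a slide of a component, or of an edge of $\Gamma$, over another component.

Moves preserve $\tilde N(\ell)$. They change the basis of $C(\ell)$ by elementary matrices, or by monomial matrices with entries in $\pm\pi$. A sequence of moves therefore has a *determinant* $\pm\gamma\in\mathbb Z[H_1(W)]$ with $\gamma\in H_1(W)$.

We write $H$ for the 0-framed Hopf link in a small ball near $D$, with short base ribbons. Adding $H$ to a link forms the connected sum with $S^2\times S^2$.

### 3.2 The invariant

Draw $\ell$ and $\Gamma$ in the complement of the dotted circles. Cut the components of $\ell$ and lead their ends to $D$ along the base ribbons. Insert the morphism $c$ on the strands passing through each dotted circle, and evaluate the resulting diagram.

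This gives a morphism $L^{\otimes m}\otimes Y\to\mathbf 1$, where $Y$ is the product of the colours at the ends of $\Gamma$. By the cutting property it is invariant under (M0). Precomposing with $\Lambda^{\otimes m}$ defines
$$J_{\mathcal C}(W,\Gamma)\in\operatorname{Hom}(Y,\mathbf 1),$$
which is invariant under 2-deformations [BM03, BD24, CGHP23].

From now on we suppress $Y$. The versions defined with a modified trace are obtained by taking $Y=P^*\otimes P$ with $P$ projective.

### 3.3 Normal forms

**Proposition 3.1.** *Let $(W,\Gamma)$ and $(W',\Gamma')$ be diffeomorphic. After adding cancelling pairs of 1- and 2-handles and sliding 1-handles, they are given by based links $\ell,\ell'$ in the same $\partial X$, and the diffeomorphism is isotopic to one which is the identity on $X$. Moreover:*

1. *$\tilde N(\ell)=\tilde N(\ell')$, and the matrix $G_0$ of the induced isomorphism $C(\ell)\cong C(\ell')$ is trivial in the Whitehead group of $\pi$.*
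2. *For some $b$ there is a sequence of moves from $(\ell\sqcup H^b,\Gamma)$ to $(\ell'\sqcup H^b,\Gamma')$, whose determinant is $\pm\det G_0$.*

*Proof.* **Step 1: Cerf theory.** We regard the data as two handle decompositions of one manifold, relative to $D$. As in the proof of Kirby's theorem [Cer70, Kir78], they can be joined by a path which involves no 0- or 4-handles. The path can be chosen so that handles are always attached in order of index, all births come first, and all deaths come last.

We absorb the births and deaths of 1/2-pairs into $W$ and $W'$. Along the rest of the path, the union $X$ of the handles of index at most one moves by an ambient isotopy, and its handle structure changes by slides. We absorb these changes as well.

Let $U=U_1\cup\dots\cup U_b$ be a split 0-framed unlink. What remains is a passage from $\ell\sqcup U$ to $\ell'\sqcup U$, where each $U_i$ carries a cancelling 3-handle. It consists of isotopies, 2-handle slides and 3-handle slides. In particular $\tilde N(\ell)=\tilde N(\ell')$.

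**Step 2: dual curves.** Let $M$ be the boundary obtained after attaching the 2-handles. It contains the attaching spheres $\Sigma_1,\dots,\Sigma_b$ of the 3-handles. At the start, let $a_i$ be a 0-framed meridian of $U_i$, so that $a_i$ meets $\Sigma_j$ in exactly $\delta_{ij}$ points. The link $\ell\sqcup U\cup a$ is $\ell\sqcup H^b$.

We carry the curves $a_i$ and the graph $\Gamma$ along the path, keeping $\Gamma$ disjoint from the spheres.

- A 2-handle slide does not change $M$.
- An isotopy of the spheres extends to an ambient isotopy of $M$. It changes $a$ and $\Gamma$ by isotopies and by slides over the 2-handles.
- A slide of $\Sigma_i$ over $\Sigma_j$ creates one intersection of the new $\Sigma_i$ with $a_j$. We remove it by sliding $a_j$ over $a_i$, along an arc in the new $\Sigma_i$.

This gives a sequence of moves from $\ell\sqcup H^b$ to a link $\ell'\cup U\cup a$. Since the $a_i$ are still dual to the spheres, each $U_i$ is a 0-framed meridian of $a_i$ in this link.

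**Step 3: splitting off Hopf links.** Moves preserve $\tilde N$, so each $a_i$ represents an element of $\tilde N(\ell')$. After slides over $\ell'$, it is null-homotopic in $\partial X$ and has even framing.

Slides over the meridian $U_i$ change any crossing involving $a_i$, and they change the framing of $a_i$ by $\pm2$ [GS99, Sec. 5.1]. They do not alter $\ell'$ or the position of $\Gamma$ relative to $\ell'$. In this way we reach $\ell'\sqcup H^b$.

The decoration is now isotopic to $\Gamma'$ in $\partial W'$. Isotopies and slides over $\ell'$ make it equal to $\Gamma'$.

**Step 4: the matrices.** Filter $C(\ell\sqcup H^b)$ by $P_1\subset P_2$. Here $P_1$ is spanned by the spheres, and $P_2$ is spanned by all 2-handles other than the $a_i$. The process above preserves this filtration, and $P_2/P_1=C(\ell)$.

Base each sphere through its dual curve. At the end, give $U_i$ the base ribbon parallel to that of $a_i$. Up to signs, the bases of $P_1$ and of the quotient by $P_2$ then change by products of elementary matrices. So the determinant of the whole sequence is $\pm\det G_0$.

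Finally, the basis of $P_2$ changes by elementary and monomial matrices. By additivity in the Whitehead group, $G_0$ is trivial there. ∎

**Lemma 3.2.** *Let $\ell,\ell'$ be based links in $\partial X$ with $N(\ell)=N(\ell')=N$. Let $C(\ell)\cong C(\ell')$ be an isomorphism which commutes with the boundary maps, and whose matrix $G_0$ is trivial in the Whitehead group. After adding the same split cancelling 1/2-pairs to both links and applying moves to $\ell'$, we have $G_0=1$. In that case $R_j'\in R_j[N,N]$ for all $j$.*

*Proof.* A cancelling pair replaces $G_0$ by $G_0\oplus1$. After enough of these, $G_0$ is a product of elementary and monomial matrices. Every such matrix is realised by moves. Once $G_0=1$, the boundary maps show that $R_j$ and $R_j'$ have the same class in $N/[N,N]$. ∎

## 4 Factorisation of the invariant

### 4.1 The chiral and the transparent factor

Put $B=O^{\otimes n}$. The $n$ tautological points of $\mathcal G(B)$ and the element $z$ define a homomorphism $\tilde F\to\mathcal G(B)$. We use it to regard every $w\in\tilde F$ as an algebra morphism $O\to B$.

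Add to the diagram of Section 3.2 one transparent 0-framed arc through each dotted circle, with its ends on $D$. Evaluation now gives a morphism
$$\Phi_\ell\colon B\otimes L^{\otimes m}\to\mathbf 1,\qquad J_{\mathcal C}(W,\Gamma)=\Phi_\ell(1\otimes\Lambda^{\otimes m}).$$

**Lemma 4.1.** *For $a$ in $O$, $b$ in $B$ and $v_1,\dots,v_m$ in $L$,*
$$\Phi_\ell(b\otimes v_1\otimes\dots\otimes av_j\otimes\dots\otimes v_m)=\Phi_\ell(r_j(a)b\otimes v_1\otimes\dots\otimes v_m).$$

*Proof.* The left side is the diagram with an additional transparent strand parallel to $\ell_j$. This strand can cross itself and all other coloured strands freely. It can therefore be pulled away from $\ell_j$ and into the concatenation of standard arcs spelled by $R_j$. Its framing contributes $\theta^{f_j}$. The result is multiplication of $b$ by $r_j(a)$. ∎

Let $I=I(r)\subset B$, and let $B^I$ be its annihilator. Both depend only on $\tilde N(\ell)$. By Lemma 4.1, the restriction of $\Phi_\ell$ to $B^I\otimes L^{\otimes m}$ descends to a morphism
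$$\bar\Phi_\ell\colon B^I\otimes\bar L^{\otimes m}\to\mathbf 1 .$$
We define the *chiral factor* and the *transparent factor* by
$$Z(\ell)=\bar\Phi_\ell\circ(\mathrm{id}\otimes\bar\Lambda^{\otimes m})\colon B^I\otimes(K^*)^{\otimes m}\to\mathbf 1,\qquad \delta(\ell)=\delta(r)\colon K^{\otimes m}\to B^I .$$
The first depends also on $\Gamma$, which we omit from the notation. Equation (2.1) and Lemma 4.1 give:

**Proposition 4.2.** $J_{\mathcal C}(W,\Gamma)=Z(\ell)\circ(\delta(\ell)\otimes\mathrm{id})\circ\mathrm{coev}_{K^{\otimes m}}$.

### 4.2 Behaviour of the chiral factor under moves

Since $K^*$ is invertible and transparent, its coaction is $\mathrm{id}\otimes\chi$ for a group-like element $\chi\colon\mathbf 1\to O$. By Lemma 2.2 we have $\chi^2=1$. Since $\theta_K=\mathrm{id}$, we have $z(\chi)=1$.

For $w\in\tilde F$, multiplication by $w(\chi)$ on $B^I$ depends only on the class $\gamma$ of $w$ in $H_1(W)$. We denote it by $\chi(\gamma)$.

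**Proposition 4.3.**

1. *$Z(\ell\sqcup H)=Z(\ell)\otimes h$.*
2. *If a sequence of moves with determinant $\pm\gamma$ takes $\ell$ to $\ell'$, then $Z(\ell')=Z(\ell)\circ(\chi(\gamma)\otimes\mathrm{id})$.*

*Proof.* Part 1 holds because $H$ is split and evaluates to $\omega$. For part 2 we go through the moves. Invariance under (M0) holds already for $\Phi_\ell$.

**(M1).** Up to isotopy, the new ribbon of $\ell_j$ first follows a based framed loop $g$, disjoint from $\ell$, and then follows the old ribbon. By naturality of the coaction, $\Phi_{\ell'}$ is obtained from $\Phi_{\ell\cup g}$ by applying $\rho_L\colon L\to L\otimes L$ to the $j$-th input and feeding the second output into $g$.

On $B^I$, the morphism $\Phi_{\ell\cup g}$ descends to $\bar L$ in the inputs belonging to $\ell$, by Lemma 4.1. Using naturality again,
$$\rho_{\bar L}\circ\bar\Lambda=(\bar\Lambda\otimes\mathrm{id})\circ\rho_{K^*}=\bar\Lambda\otimes\chi .$$
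So the loop $g$ receives the colour $\chi$. By Lemma 4.1 this amounts to multiplication by $\chi([g])$, as required.

**(M2).** An exchange precomposes $\Phi_\ell$ with a braiding, and so multiplies $Z(\ell)$ by $\epsilon$. A reversal precomposes it with $S^{\pm1}$, and by Lemma 2.3 it also multiplies $Z(\ell)$ by $\epsilon$.

Now take $\ell=H$ in $S^3$. An isotopy interchanges the two oriented components of $H$, and by the case (M1) the base ribbons are immaterial there. Hence $h=\epsilon h$. As $h\neq0$, we get $\epsilon=1$.

**(M3).** Using (M1) and (M2), we may assume that the band of the slide follows the base ribbons of two adjacent components. Then $\Phi_{\ell'}$ is $\Phi_\ell$ precomposed with
$$(\mathrm{id}\otimes\mu)\circ(\Delta\otimes\mathrm{id})$$
in the corresponding inputs. This morphism descends to $\bar L\otimes\bar L$. It fixes $\bar\Lambda\otimes\bar\Lambda$, because $\bar\Lambda$ is an integral.

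For an edge of $\Gamma$ coloured by $V$, pull the edge into $D$ along the band. The same argument then applies with $\rho_V$ in place of $\Delta$. ∎

### 4.3 The main theorem

For homeomorphisms we use two classical results. First, a homeomorphism of compact manifolds is a simple homotopy equivalence [Cha74]. Second, suppose that a homeomorphism $W\to W'$ of compact oriented smooth 4-manifolds is smooth on the boundary. Then its boundary restriction extends, for some $k$, to a diffeomorphism
$$W\#k(S^2\times S^2)\to W'\#k(S^2\times S^2),$$
see [Gom84] and [Kre99, Thm. 2].

**Theorem 4.4.** *Let $\mathcal C$ be a unimodular finite ribbon category, and let $(W,\Gamma)$ and $(W',\Gamma')$ be decorated 2-handlebodies. Assume one of the following:*

1. *they are diffeomorphic;*
2. *they are homeomorphic, and either $H_1(W;\mathbb Z/2)=0$ or $\mathcal E$ is unimodular.*

*Then $J_{\mathcal C}(W,\Gamma)=J_{\mathcal C}(W',\Gamma')$.*

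*Proof.* We first show that 2-deformations bring us to based links $\ell,\ell'$ in the same $\partial X$ such that
$$\tilde N(\ell)=\tilde N(\ell'),\qquad R_j'\in R_j[N,N],\qquad Z(\ell)=Z(\ell'). \tag{4.1}$$

In case 1, apply Proposition 3.1 and then Lemma 3.2. The cancelling pairs added in the lemma are split, so they do not disturb the sequence of moves. We obtain the first two conditions, together with a sequence of determinant $\pm1$ from $\ell\sqcup H^b$ to $\ell'\sqcup H^b$. By Proposition 4.3,
$$Z(\ell)\otimes h^{\otimes b}=Z(\ell')\otimes h^{\otimes b}.$$
Since $h$ is invertible, (4.1) follows.

In case 2, apply Proposition 3.1 to the stable diffeomorphism. The preliminary operations in that proposition leave the $k$ Hopf links split. We obtain links $\ell,\ell'$ for $W,W'$ with the same $\tilde N$, and a sequence of moves from $\ell\sqcup H^b$ to $\ell'\sqcup H^b$.

The homeomorphism and the stable diffeomorphism agree on the boundary, and $\pi_1(\partial W)\to\pi_1(W)$ is onto. So they induce the same map on fundamental groups. The homeomorphism is therefore homotopic to a map of pairs which is the identity on $X$. This map induces an isomorphism $C(\ell)\cong C(\ell')$ with trivial Whitehead torsion, and Lemma 3.2 gives $R_j'\in R_j[N,N]$.

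By Proposition 4.3, $Z(\ell)$ and $Z(\ell')$ differ by $\chi(\gamma)$ for some $\gamma\in H_1(W)$. If $H_1(W;\mathbb Z/2)=0$, then $\gamma$ is a square and $\chi(\gamma)=1$. If $\mathcal E$ is unimodular, then $K\cong\mathbf 1$ and $\chi=1$. This proves (4.1) in case 2.

By Proposition 4.2 it remains to show that $\delta(\ell)=\delta(\ell')$. Write $\tilde N=\tilde N(\ell)$. By (4.1), each $r_j^{-1}r_j'$ lies in $[\tilde N,\tilde N]$ or in $z[\tilde N,\tilde N]$. The second possibility forces $z\in\tilde N$.

If $z\notin\tilde N$, or if $z=1$ in $\mathcal G(\mathbf 1)$, then Proposition 2.4 applies to the image of $\tilde F$ in $\mathcal G(B)$. Otherwise $z(O^+)=\mathbf 1$ is contained in $I$. Then $B^I=0$, and both delta functions vanish. ∎

**Remark 4.5.** Suppose that the twist is trivial on $\mathcal E$. We show that $\mathcal E$ is then unimodular.

The endomorphism $\tau$ of $L$ which adds a twist to an arc descends to $\bar L$. It is convolution of the identity with $\varepsilon\tau$, so it fixes the cointegral $\bar\omega(\bar\Lambda\otimes-)$. Hence the Hopf link with framings $(0,1)$ also has chiral factor $h\neq0$.

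One slide turns this link into the unlink with framings $(1,-1)$. So the $1$-framed unknot gives a non-zero morphism $K^*\to\mathbf 1$. Therefore $K\cong\mathbf 1$.

## 5 Consequences and an example

**Corollary 5.1.** *Let $W$ be a contractible 2-handlebody.*

1. *If $\partial W=S^3$, then $J_{\mathcal C}(W)=1$.*
2. *For every diffeomorphism $f$ of $\partial W$ fixing $D$ pointwise and every decoration $\Gamma$, we have $J_{\mathcal C}(W,\Gamma)=J_{\mathcal C}(W,f(\Gamma))$.*

*Proof.* By [Fre82], $W$ is homeomorphic to the ball in case 1, and $f$ extends to a homeomorphism of $W$ in case 2. Now apply Theorem 4.4. ∎

Part 1 applies to the decompositions of the ball in [Gom91] and to potential exotic 4-balls. Part 2 applies to corks.

Next let $\mathcal C$ be symmetric, with its trivial twist. Then $O=L$, $\bar L=\mathbf 1$ and $K=\mathbf 1$, and Proposition 4.2 becomes
$$J_{\mathcal C}(W)=\lambda^{\otimes n}\circ\delta(R_1,\dots,R_m). \tag{5.1}$$
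This depends only on the presentation $\langle x_1,\dots,x_n\mid R_1,\dots,R_m\rangle$, and it is an Andrews–Curtis invariant of the corresponding 2-complex.

**Corollary 5.2.** *For a unimodular finite symmetric tensor category, the invariant (5.1) depends only on the simple homotopy type of the 2-complex.*

*Proof.* Given a simple homotopy equivalence, add to each presentation the generators of the other, together with relations defining them. These are Andrews–Curtis moves. The equivalence is then homotopic to one which is the identity on the common 1-skeleton. Thicken both complexes, and apply Lemma 3.2 and Proposition 2.4. ∎

The factorisation also bears on closed manifolds.

**Corollary 5.3.** *If a 0-framed meridian coloured by $\Lambda$ acts non-trivially on some object of $\mathcal C$, then $J_{\mathcal C}$ is non-zero on the punctured $S^2\times S^2$.*

*Proof.* The meridian acts through $\omega(\Lambda\otimes-)$. By (2.1), this morphism contains the factor $\varepsilon|_K\colon K\to\mathbf 1$. So $\varepsilon|_K$ is non-zero, and hence invertible.

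For the link $H$ in $S^3$, the transparent factor is $(\varepsilon|_K)^{\otimes2}$ and the chiral factor is $h$. Both are invertible. ∎

Non-vanishing of this meridian is the condition under which [CGHP23] attach 3-handles. So whenever their construction extends to closed 4-manifolds, it does not vanish on $S^2\times S^2$.

**Example 5.4.** Let $\Bbbk$ have characteristic $p$, and let $\mathcal C$ be the category of representations of the group scheme $\alpha_p$. Then $O=\Bbbk[x]/(x^p)$ with $x$ primitive. The integral is $\Lambda=x^{p-1}$, and $\lambda$ extracts the coefficient of $x^{p-1}$.

Let $a_{ji}$ be the exponent sum of the $i$-th generator in $R_j$. By (5.1), $J_{\mathcal C}(W)$ is the coefficient of $(x_1\cdots x_n)^{p-1}$ in
$$\prod_{j=1}^m\Big(\sum_{i=1}^na_{ji}x_i\Big)^{p-1}\in\Bbbk[x_1,\dots,x_n]/(x_1^p,\dots,x_n^p).$$
This vanishes unless $m=n$. For $m=n$, row operations show that it equals $\det(a)^{p-1}$. So $J_{\mathcal C}(W)$ is $1$ if $W$ is $\mathbb F_p$-acyclic, and $0$ otherwise.

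In particular the invariant is non-zero on contractible handlebodies, but it is destroyed by every stabilisation. The same holds for the Deligne product of $\mathcal C$ with any modular category, whenever the latter's invariant is non-zero. For these categories no stabilisation can be cancelled from $J_{\mathcal C}$ itself, while $h$ is still invertible.

## References

[BD24] A. Beliakova, M. De Renzi, *Kerler–Lyubashenko functors on 4-dimensional 2-handlebodies*, Int. Math. Res. Not. (2024), arXiv:2105.02789.

[BLM05] A. Borovik, A. Lubotzky, A. Myasnikov, *The finitary Andrews–Curtis conjecture*, Progr. Math. 248 (2005).

[BM03] I. Bobtcheva, M. G. Messia, *HKR-type invariants of 4-thickenings of 2-dimensional CW complexes*, Algebr. Geom. Topol. 3 (2003).

[BQ05] I. Bobtcheva, F. Quinn, *The reduction of quantum invariants of 4-thickenings*, Fund. Math. 188 (2005).

[Bru00] A. Bruguières, *Catégories prémodulaires, modularisations et invariants des variétés de dimension 3*, Math. Ann. 316 (2000).

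[Cer70] J. Cerf, *La stratification naturelle des espaces de fonctions différentiables réelles et le théorème de la pseudo-isotopie*, Publ. Math. IHÉS 39 (1970).

[CGHP23] F. Costantino, N. Geer, B. Haïoun, B. Patureau-Mirand, *Skein (3+1)-TQFTs from non-semisimple ribbon categories*, arXiv:2306.03225.

[Cha74] T. A. Chapman, *Topological invariance of Whitehead torsion*, Amer. J. Math. 96 (1974).

[CSZ25] K. Coulembier, M. Stroiński, T. Zorman, *Simple algebras and exact module categories*, arXiv:2501.06629.

[EGNO] P. Etingof, S. Gelaki, D. Nikshych, V. Ostrik, *Tensor Categories*, AMS, 2015.

[Fre82] M. Freedman, *The topology of four-dimensional manifolds*, J. Differential Geom. 17 (1982).

[Gom84] R. Gompf, *Stable diffeomorphism of compact 4-manifolds*, Topology Appl. 18 (1984).

[Gom91] R. Gompf, *Killing the Akbulut–Kirby 4-sphere, with relevance to the Andrews–Curtis and Schoenflies problems*, Topology 30 (1991).

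[GS99] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, AMS, 1999.

[HM93] C. Hog-Angeloni, W. Metzler, *The Andrews–Curtis conjecture and its generalizations*, in: Two-Dimensional Homotopy and Combinatorial Group Theory, Cambridge Univ. Press, 1993.

[HR25] A. Hofer, I. Runkel, *Non-semisimple CFT/TFT correspondence I: General setup*, arXiv:2511.21231.

[Kir78] R. Kirby, *A calculus for framed links in $S^3$*, Invent. Math. 45 (1978).

[KL01] T. Kerler, V. Lyubashenko, *Non-Semisimple Topological Quantum Field Theories for 3-Manifolds with Corners*, Lecture Notes in Math. 1765, Springer, 2001.

[Kre99] M. Kreck, *Surgery and duality*, Ann. of Math. 149 (1999).

[Lyu95] V. Lyubashenko, *Modular transformations for tensor categories*, J. Pure Appl. Algebra 98 (1995).

[Müg00] M. Müger, *Galois theory for braided tensor categories and the modular closure*, Adv. Math. 150 (2000).

[Qui95] F. Quinn, *Lectures on axiomatic topological quantum field theory*, in: Geometry and Quantum Field Theory, AMS, 1995.

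[Reu23] D. Reutter, *Semisimple four-dimensional topological field theories cannot detect exotic smooth structure*, J. Topol. 16 (2023).

[Shi17] K. Shimizu, *On unimodular finite tensor categories*, Int. Math. Res. Not. (2017).

[Shi19] K. Shimizu, *Non-degeneracy conditions for braided finite tensor categories*, Adv. Math. 355 (2019).
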